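# Logarithmic decay of critical clusters for Bernoulli and Gaussian percolation in all dimensions $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge 3$. We prove that $\mathbb P(n\le |C_o|<\infty)\le A(\log n)^{-1/20}$, uniformly in the parameter, for Bernoulli percolation on $\mathbb Z^d$. The same bound holds for the excursion sets of a class of positively correlated Gaussian fields on $\mathbb Z^d$ that includes the massive free field. Hence these dependent models have no infinite cluster at criticality. For Bernoulli percolation we obtain a logarithmic bound on the critical one-arm probability, and a short proof that $\theta(p_c)=0$ which does not use the Kozma–Nitzan inequality. The main tools are the FKG inequality and a new variance bound for sums over clusters.

## 1. Introduction

### 1.1 Previous results

Dewan and Muirhead [DM] bound critical one-arm probabilities from below for Gaussian percolation. They point out that the more basic opposite question, whether these probabilities tend to zero at all, had been settled only for positively correlated planar fields and for independent percolation in dimension $d\ge11$. The latter case rests on the lace expansion [HS, FH].

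For independent percolation this question was answered in 2026. Kozma and Nitzan [KN] had reduced $\theta(p_c)=0$ to a gluing inequality on finite graphs, which was proved in [Le, O1]; see also [BR, Jo]. The conclusion has been extended to quasi-transitive graphs [O2] and to long-range models [Pe], and the inequality to the random-cluster model [JLS]. Two problems remained.

* **Rate.** For Bernoulli percolation in dimensions $3\le d\le 10$, the only bound I know on the critical probability of reaching distance $R$ is $\exp(-c\log^*R)$, where $\log^*$ is the iterated logarithm. See the account in [Is, §10.1].
* **Dependence.** The proofs of the gluing inequality use the law of the configuration outside an explored cluster, and I know of no version for Gaussian excursion sets. To my knowledge $\theta(\ell_c)=0$ was open in every dimension $d\geq3$ for the dependent fields of [DM], including the massive free field.

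### 1.2 Results

A *periodic graph* is a connected, locally finite graph on which $\mathbb Z^d$ acts freely by automorphisms with finitely many orbits. We consider two families of models.

**(B)** Bernoulli bond or site percolation with parameter $p\in[0,1]$ on a periodic graph.

**(G)** The excursion set $\{f+\ell\ge0\}$, with parameter $\ell\in\mathbb R$, of a stationary centred Gaussian field $f$ on $\mathbb Z^d$ whose covariance $K$ satisfies
$$0\le K(x)\le \text{const}\cdot(1+|x|)^{-\beta}\ \text{ for some }\beta>d,\qquad \rho(\xi):=\sum_xK(x)e^{i\xi\cdot x}>0\ \text{ for all }\xi .$$

Family (G) contains every positively correlated lattice field satisfying the basic assumptions of [DM] whose spectral density does not vanish. Examples are the massive free field with any positive mass, and the Bargmann–Fock field sampled on $\delta\mathbb Z^d$ for any $\delta>0$.

Let $C_o$ be the open cluster of a vertex $o$, with $C_o=\emptyset$ if $o$ is closed. Put $\theta=\mathbb P(|C_o|=\infty)$.

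**Theorem 1.** *Let $d\ge3$. In (B) and in (G) there is $A<\infty$, depending only on the graph or on the covariance, such that for every value of the parameter and every $n\ge2$,*
$$\mathbb P(n\le|C_o|<\infty)\le A(\log n)^{-1/20}.$$
*Consequently:*

1. *$\theta$ is a continuous function of the parameter. In particular $\theta(p_c)=0$ in (B) and $\theta(\ell_c)=0$ in (G).*
2. *At criticality, $o$ is connected to distance $R$ with probability $O((\log R)^{-1/20})$.*
3. *At distance $\delta$ above the critical parameter, $\theta=O((\log 1/\delta)^{-1/20})$.*

The exponent $1/20$ is not optimised. The true decay is expected to be polynomial, and that is not proved here. Fields on $\mathbb R^d$ and the massless free field are not covered.

Theorem 1 follows from a general statement on tori. Fix a periodic graph $G$ and a vertex $o$. For large $N$, let $G_N=G/N\mathbb Z^d$ have vertex set $V$. Identify the orbit of $o$ with $\mathbb T=(\mathbb Z/N\mathbb Z)^d$, so that $o=0$. A random site configuration $\omega\in\{0,1\}^V$ is *$\kappa$-admissible* if the following hold.

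* **(A1)** Its law is invariant under $\mathbb T$, and every site is open with probability at least $1/\kappa$.
* **(A2)** It satisfies the FKG inequality: increasing functions of $\omega$ have nonnegative covariance.
* **(A3)** There is a random variable $g$ such that the sites are independent given $g$, and $\operatorname{Var}F\le\kappa\,\mathbb E\operatorname{Var}(F\mid g)$ for every function $F$ of $\omega$.

Put $M(h)=\mathbb E[1-e^{-h|C_o|}]$.

**Theorem 2.** *Let $d\ge3$ and $\kappa\geq1$. There is $h_*>0$, depending only on $G$, $o$ and $\kappa$, with the following property. Let $0<h\le h_*$, $J=\log(1/h)$ and $N=\lceil e^{J^2}\rceil$. For every $\kappa$-admissible configuration on $G_N$,*
$$M(h)\ge J^{-1/20}\quad\Longrightarrow\quad M(2h)-M(h)\le h^{1/100}.$$

The main ingredient is the following inequality. It says that the clusters of a given size fluctuate hardly more than the points of a Poisson process. Throughout, $\sum_C$ denotes a sum over open clusters, viewed as vertex sets.

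**Theorem 3.** *Consider independent site percolation, with arbitrary site probabilities in $[0,1]$, on a finite graph with vertex set $V$, $|V|\ge16$, and degrees at most $\Delta$, where $\Delta\ge1$. Let $m\ge1$, and let $\phi:2^V\to[0,|V|]$ vanish unless $m\le|C|<2m$. Then*
$$\operatorname{Var}\Big(\sum_C\phi(C)\Big)\le A_\Delta\,\log\log|V|\,\Big(1+E\sum_C\phi(C)^2\Big),$$
*where $A_\Delta$ depends only on $\Delta$.*

### 1.3 Outline and credit

Let $S_v$ count the connected pairs $(x,x+v)$, and let $Q_v$ measure how often such pairs lie in different large clusters. Ignoring small losses and normalising by the volume, we prove
$$Q_{\lambda v}\lesssim\lambda\operatorname{Cov}(S_{\lambda v},S_v)\qquad\text{and}\qquad \operatorname{Var}S_v\lesssim Q_v .$$
The first bound comes from FKG, provided large clusters are not too rare. The second comes from Theorem 3. Together they show that $\sqrt{Q_v}$ grows roughly linearly in $|v|$.

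It follows that distinct clusters of about $1/h$ sites seldom share a box of side well below $h^{-1/2}$. When $d\ge3$ such a box can have far more than $1/h$ sites, so these clusters must have small density.

For nearest neighbours, the bound on $Q_v$ is a version of Hutchcroft's two-ghost inequality [H1], which descends from Aizenman, Kesten and Newman [AKN]. Cerf [Ce] transferred the estimate of [AKN] to distant points with a polynomial loss. Hutchcroft [H2] compared two-ghost bounds at long distances with volume constraints in long-range percolation, where long edges supply those bounds. Our contribution is to obtain them, with a small enough loss, without long edges.

Lemma 4 below adapts the level-one inequality [Ta], in the spirit of the entropic bound of [DM]. Revealing a configuration through Brownian motions is Eldan's stochastic localisation; compare [EG].

## 2. The variance inequality

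In this section we work in the setting of Theorem 3, and $\lesssim$ hides constants depending only on $\Delta$. For a connected set $C$, let $\bar C$ be $C$ together with its neighbours. The set $C$ is a cluster exactly when $C$ is open and $\bar C\setminus C$ is closed.

### 2.1 Clusters that are unlikely at every vertex

**Lemma 4.** *Let $\omega_v=\mathbf 1\{\xi_v\ge b_v\}$, where the $\xi_v$ are independent standard Gaussians and $b_v\in[-\infty,\infty]$. Let $\mathcal C$ be a family of nonempty sets, let $\Psi$ be the number of clusters in $\mathcal C$, and put $y=E\Psi$. If $P(C_u\in\mathcal C)\le\nu$ for every $u$, then*
$$\sum_v E[\Psi\xi_v]^2\le2(\Delta+1)\,\nu\,y\log(|V|/y),$$
*where the right side is $0$ if $y=0$.*

*Proof.* Assume $y>0$. For $c\in\mathbb R^V$ put $Z(C)=\sum_{v\in\bar C}(c_v\xi_v-c_v^2/2)$.

Whether $C$ is a cluster depends only on $(\xi_v)_{v\in\bar C}$. Hence $E\sum_{C\in\mathcal C}e^{Z(C)}$ equals the mean of $\Psi$ when $\xi$ is replaced by $\xi+c$, which is at most $|V|$. Jensen's inequality for the probability measure $y^{-1}E\sum_{C\in\mathcal C}$ gives
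$$y\log\frac{|V|}y\ \ge\ E\sum_{C\in\mathcal C}Z(C)=\sum_vc_vE[\Psi\xi_v]-\frac12\sum_vc_v^2\,E\sum_{C\in\mathcal C}\mathbf 1\{v\in\bar C\}.$$
A cluster with $v\in\bar C$ contains $v$ or a neighbour of $v$, so the last expectation is at most $(\Delta+1)\nu$. Now take $c_v=E[\Psi\xi_v]/((\Delta+1)\nu)$. ∎

### 2.2 Conditioning on one cluster

**Lemma 5.** *Let $\Phi=\sum_C\psi(C)$, where $0\le\psi\le1$ and $\psi(C)=0$ for $|C|<m$. Let $H$ be an event determined by $C_u$ on which $|C_u|\le2m$, and let $q=P(H)>0$. Then*
$$\operatorname{Cov}(\mathbf 1_H,\Phi)\le49\Delta\,q\log(e/q).$$

*Proof.* Explore $C_u$: reveal $u$, and then reveal the unrevealed neighbours of revealed open sites one at a time, until none are left. Put
$$\Phi'=\sum_{C\not\ni u}\psi(C),\qquad Z=e^{-|C_u|/m}.$$
Let $\mu_k$ and $z_k$ be the conditional expectations of $\Phi'$ and $Z$ after $k$ steps. We claim that $\sqrt{z_k}\,e^{\mu_k/(48\Delta)}$ is a supermartingale.

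Fix the first $k$ steps and let $x$ be the next site. For $i\in\{0,1\}$, let $E^i$ denote expectation with the revealed sites fixed and $\omega_x$ set to $i$. Write $\mu^i=E^i\Phi'$ and $z^i=E^iZ$.

In a configuration with $x$ closed, let $\mathcal N\le\Delta$ be the number of clusters that are adjacent to $x$, do not contain $u$, and have at least $m$ sites. Opening $x$ joins all clusters adjacent to $x$ to the cluster of $u$, and changes no other cluster. Therefore
$$0\le\mu^0-\mu^1\le E^0\mathcal N,\qquad z^0-z^1\ge(1-e^{-1})E^0[Z\mathbf 1_{\mathcal N\ge1}]\ge\frac{E^0[Z\mathcal N]}{2\Delta}.$$

Fix a connected set $T\not\ni u$. On the event that $T$ is a cluster, $C_u$ equals the cluster of $u$ in the graph with $\bar T$ deleted (empty if $u\in\bar T$). This latter cluster is independent of the event, and is always contained in $C_u$. Thus
$$E^0[Z\mathbf 1_{T\text{ is a cluster}}]\ge z^0\,E^0[\mathbf 1_{T\text{ is a cluster}}].$$
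Summing over the sets $T$ that $\mathcal N$ can count gives $E^0[Z\mathcal N]\ge z^0E^0\mathcal N$. Hence
$$0\le\mu^0-\mu^1\le\min\Big\{\Delta,\ 2\Delta\,\frac{z^0-z^1}{z^0}\Big\}.\tag{1}$$

Let $X=z_{k+1}/z_k$ and $Y=(\mu_{k+1}-\mu_k)/(48\Delta)$. If $x$ is open with probability $p_x$, then
$$z_{k+1}-z_k=(p_x-\omega_x)(z^0-z^1),\qquad \mu_{k+1}-\mu_k=(p_x-\omega_x)(\mu^0-\mu^1).$$
Since $z_k\le z^0$, (1) gives $|Y|\le\frac1{24}\min\{1,|X-1|\}$.

Put $s=\sqrt X-1$. We have $\min\{1,|X-1|\}\le3|s|$, so $|Y|\le|s|/8$. Therefore
$$\sqrt X\,e^Y\le1+s+Y+Y^2+2|s||Y|\le1+s+\frac{s^2}2+Y=1+\frac{X-1}2+Y.$$
The right side has conditional mean $1$, which proves the claim.

At the end of the exploration $z_\infty=Z$, so
$$E\big[e^{-|C_u|/(2m)}\,e^{(\mu_\infty-\mu_0)/(48\Delta)}\big]\le\sqrt{z_0}\le1 .$$
On $H$ the first factor is at least $e^{-1}$. Jensen's inequality gives
$$E[\Phi'\mid H]-E\Phi'=E[\mu_\infty-\mu_0\mid H]\le48\Delta\log(e/q).$$
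The lemma follows because $\Phi'\le\Phi\le\Phi'+1$. ∎

### 2.3 Proof of Theorem 3

We reveal the configuration gradually. Lemma 4 applies while the relevant clusters are unlikely at every vertex. Once one becomes moderately likely, we set it aside and apply Lemma 5.

Put
$$L=\log|V|,\qquad \nu=L^{-4},\qquad t_*=1-|V|^{-10}.$$
Realise $\omega_v=\mathbf 1\{W_v(1)\ge b_v\}$, where the $W_v$ are independent standard Brownian motions. Write $P_t$ and $E_t$ for conditioning on the motions up to time $t$. Under $P_t$ the sites are independent, also when $t$ is a stopping time. For any function $F$ of $\omega$ and $t<1$, Itô's formula gives
$$dE_tF=\frac1{\sqrt{1-t}}\sum_vE_t[F\xi^t_v]\,dW_v(t),\qquad \xi_v^t=\frac{W_v(1)-W_v(t)}{\sqrt{1-t}}.\tag{2}$$

**Step 1: a decomposition.** Let $\mathcal C$ be any family of sets with sizes in $[m,2m)$, and let $\Psi$ count the clusters in $\mathcal C$. Set $\tau_0=0$ and $\mathcal C_0=\mathcal C$.

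Given $\tau_i$ and $\mathcal C_i$, let $\tau_{i+1}$ be the first $t\in[\tau_i,t_*]$ at which some vertex $u$ satisfies $P_t(C_u\in\mathcal C_i)\ge\nu$. Let $u_{i+1}$ be the first such vertex in a fixed order, and put
$$H_{i+1}=\{C_{u_{i+1}}\in\mathcal C_i\},\qquad\mathcal C_{i+1}=\{C\in\mathcal C_i:u_{i+1}\notin C\}.$$
If there is no such time, stop and set $I=i$ and $\tau_{I+1}=t_*$. The vertices $u_i$ are distinct, so $I\le|V|$.

Let $\Psi_i$ count the clusters in $\mathcal C_i$. Then $\Psi_{i-1}=\Psi_i+\mathbf 1_{H_i}$. Telescoping gives
$$\Psi-E\Psi=\sum_{i=1}^I\big(\mathbf 1_{H_i}-P_{\tau_i}(H_i)\big)+R'+R'',\tag{3}$$
where
$$R'=\sum_{i=0}^I\big(E_{\tau_{i+1}}\Psi_i-E_{\tau_i}\Psi_i\big),\qquad R''=\Psi_I-E_{t_*}\Psi_I .$$

**Step 2: the remainder.** The family $\mathcal C_i$ is known at time $\tau_i$. So $R'$ is a stochastic integral, whose integrand on $(\tau_i,\tau_{i+1})$ is given by (2) with $F=\Psi_i$. On that interval Lemma 4 applies to $\mathcal C_i$ under $P_t$.

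We have $y\log(|V|/y)\le3Ly+|V|^{-2}$ for all $y>0$, and $\Psi_i\le\Psi$. The Itô isometry therefore gives
$$E[R'^2]\le2(\Delta+1)\nu\,\big(3L\,E\Psi+|V|^{-2}\big)\int_0^{t_*}\frac{dt}{1-t}\lesssim L^{-2}E\Psi+|V|^{-2}.$$

The configuration $\omega^*_v=\mathbf 1\{W_v(t_*)\ge b_v\}$ is known at time $t_*$, and $P(\omega\ne\omega^*)\lesssim|V|\sqrt{1-t_*}=|V|^{-4}$. Hence
$$E[R''^2]\le E\big[(\Psi_I(\omega)-\Psi_I(\omega^*))^2\big]\lesssim|V|^{-2}.$$
Together these bounds give
$$\|R'+R''\|_2\lesssim L^{-1}\sqrt{E\Psi}+|V|^{-1}.\tag{4}$$

**Step 3: integrating over the values of $\phi$.** For $s>0$ put
$$\Psi^s=\sum_C\mathbf 1\{\phi(C)>s\},\qquad\Phi_s=\sum_C\min\{\phi(C),s\}=\int_0^s\Psi^{s'}ds'.$$
Put also
$$\sigma^2=\sup_{0<s\le|V|}\operatorname{Var}\Phi_s,\qquad Q=E\sum_C\phi(C)^2=\int_0^\infty2s\,E\Psi^s\,ds .$$

Apply (3) to $\Psi=\Psi^s$, multiply by $\Phi_s-E\Phi_s$, and take expectations. For the $i$-th term of the sum, condition on time $\tau_i$ and apply Lemma 5 to $H_i$ and $\Phi_s/s$. Here $P_{\tau_i}(H_i)\ge\nu$, and
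$$E\sum_{i\le I}P_{\tau_i}(H_i)=E\sum_{i\le I}\mathbf 1_{H_i}\le E\Psi^s .$$
For the remainder use (4) and Cauchy–Schwarz. This yields
$$\operatorname{Cov}(\Psi^s,\Phi_s)\lesssim s\,E\Psi^s\log L+\sigma\big(L^{-1}\sqrt{E\Psi^s}+|V|^{-1}\big).$$

Now $\operatorname{Var}\Phi_a=2\int_0^a\operatorname{Cov}(\Psi^s,\Phi_s)\,ds$. Moreover $E\Psi^s\le\min\{|V|,Q/s^2\}$, so splitting the integral at $s=|V|^{-1/2}$ gives
$$\int_0^{|V|}\sqrt{E\Psi^s}\,ds\le1+\tfrac32L\sqrt Q .$$
Hence $\sigma^2\lesssim Q\log L+\sigma(1+\sqrt Q)$, and so $\sigma^2\lesssim(1+Q)\log L$. Since $\Phi_{|V|}=\sum_C\phi(C)$, the theorem follows. ∎

## 3. A triangle inequality for contacts between clusters

In Sections 3 and 4 we work in the setting of Theorem 2. The symbol $\lesssim$ now hides constants depending only on $G$, $o$ and $\kappa$. Note that $|V|\lesssim|\mathbb T|$.

For $t>0$, mark each site with probability $1-e^{-t}$, independently of each other and of $\omega$. Write $\mathbb P^t$ for the joint law. It satisfies FKG, being a product of measures that do.

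Call a cluster *marked* if it contains a marked site, and let $\mathcal G$ be the union of the marked clusters. Thus $\mathbb P^t(0\in\mathcal G)=M(t)$.

Write $x\sim y$ if $x=y$, if $x$ and $y$ lie in the same cluster, or if both lie in $\mathcal G$. This is an equivalence relation, and it increases with $\omega$ and with the marks.

For $v\in\mathbb T$ and disjoint sets $X,X'\subset V$, let $n_v(X,X')$ be the number of $x\in\mathbb T$ such that one of $x,x+v$ lies in $X$ and the other lies in $X'$. Define
$$S_v=\#\{x\in\mathbb T:x\sim x+v\},\qquad Q_v(t)=\frac1{|\mathbb T|}\,\mathbb E^t\sum_{C\text{ unmarked}}n_v(C,\mathcal G)^2 .$$
Finally put $\gamma=1/100$, $\Lambda=\log\log|V|$ and
$$D(v)=\max\Big\{1,\ \sup_{h\le t\le1}t^\gamma\sqrt{Q_v(t)}\Big\}.$$
Then $D(v)=D(-v)<\infty$ and $D(0)=1$.

**Lemma 6.** *Let $B\subset\{0\sim v\}$ be an increasing event, and let $B_x$ be its translate by $x\in\mathbb T$. Then*
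$$\mathbb P^t(B)\,|\mathbb T|\,Q_v(t)\le\operatorname{Cov}^t\Big(S_v,\sum_x\mathbf 1_{B_x}\Big).$$

*Proof.* Let $S_v^x$ be the value of $S_v$ after merging the equivalence classes of $x$ and $x+v$. It is an increasing function, and it equals $S_v$ on $B_x$. By FKG,
$$\mathbb E^t[S_v\mathbf 1_{B_x}]=\mathbb E^t[S_v^x\mathbf 1_{B_x}]\ge\mathbb P^t(B)\,\mathbb E^tS_v^x .$$
Thus $\operatorname{Cov}^t(S_v,\mathbf 1_{B_x})\ge\mathbb P^t(B)\,\mathbb E^t[S_v^x-S_v]$.

We always have $S_v^x\ge S_v$. If $C$ is unmarked, each of the $n_v(C,\mathcal G)$ points $x$ counted by $n_v(C,\mathcal G)$ satisfies $S_v^x-S_v=n_v(C,\mathcal G)$. Summing over $x$ proves the lemma. ∎

**Lemma 7.** *For $h\le t\le1$ and $v\in\mathbb T$,*
$$\operatorname{Var}^tS_v\lesssim\Lambda\,|\mathbb T|\,t^{-2\gamma}D(v)^2 .$$

*Proof.* Since $S_0$ is constant, we may assume $v\ne0$.

**The marks.** Given $\omega$, the clusters are marked independently, and marking $C$ increases $S_v$ by $n_v(C,\mathcal G\setminus C)$. The Efron–Stein inequality gives
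$$\mathbb E\operatorname{Var}^t(S_v\mid\omega)\le|\mathbb T|\,Q_v(t)\le|\mathbb T|\,t^{-2\gamma}D(v)^2.$$
It remains to bound the variance of the increasing function $F=\mathbb E^t[S_v\mid\omega]$. By (A3) it suffices to bound $\|F\|^2$, where $\|X\|=(\mathbb E\operatorname{Var}(X\mid g))^{1/2}$ is a seminorm.

**Reduction to a sum over clusters.** Two distinct clusters of sizes $a$ and $b$ fail to be both marked with probability
$$1-(1-e^{-ta})(1-e^{-tb})=\int_t^\infty\big[ae^{-sa}(1-e^{-sb})+be^{-sb}(1-e^{-sa})\big]\,ds .$$
Hence $F=O_v-\sum_Cu(C,\omega)$, where $O_v$ counts the $x\in\mathbb T$ with $x$ and $x+v$ both open, and
$$u(C,\omega)=\int_t^\infty|C|e^{-s|C|}\,\bar n_s(C,\omega)\,ds,\qquad \bar n_s(C,\omega)=\sum_{y\notin C}n_v(C,\{y\})\big(1-e^{-s|C_y|}\big).$$
The quantity $\bar n_s(C,\omega)$ is the $\mathbb P^s$-mean of $n_v(C,\mathcal G)$, given $\omega$ and given that $C$ is unmarked. So $0\le u\le|V|$, and Jensen's inequality gives
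$$\mathbb E\sum_Ce^{-s|C|}\,\bar n_s(C,\omega)^2\le|\mathbb T|\,Q_v(s).\tag{5}$$

Fix $g$. Let $\phi(C)$ be the conditional mean of $u(C,\omega)$ given $g$ and given that $C$ is a cluster, with $\phi(C)=0$ if that event is null. Put $\Phi=\sum_C\phi(C)$.

Under this conditioning the sites outside $\bar C$ are independent, and both $F$ and $u(C,\cdot)$ are increasing functions of them. Applying Harris's inequality [Ha] for each $C$ and summing gives
$$\mathbb E\Big[F\sum_Cu(C,\omega)\Bigm|g\Big]\ge\mathbb E[F\Phi\mid g].$$
The two sums $\sum_Cu(C,\omega)$ and $\Phi$ have the same conditional mean. Hence $\operatorname{Var}(F\mid g)\le\operatorname{Cov}(F,O_v-\Phi\mid g)$, and Cauchy–Schwarz gives
$$\|F\|\le\|O_v\|+\|\Phi\|.$$
By conditional independence, $\|O_v\|^2\le3|\mathbb T|$.

**Summing over sizes.** For $m=1,2,4,\dots$ up to $|V|$, let $\Phi^{(m)}$ be the part of $\Phi$ coming from clusters with $m\le|C|<2m$. Put $r=\max\{t,1/m\}\in[h,1]$.

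By concavity and monotonicity in $s$, we have $\bar n_s\le(1+s/r)\bar n_r$. So for these clusters
$$u(C,\omega)\le e^{-t|C|}\Big(1+\frac{t+1/|C|}{r}\Big)\bar n_r(C,\omega)\le3e^{-t|C|}\,\bar n_r(C,\omega).$$
Since $r|C|\le t|C|+2$, we also have $e^{-2t|C|}\le e^{2-tm}e^{-r|C|}$. By Jensen's inequality and (5),
$$\mathbb E\sum_{m\le|C|<2m}\phi(C)^2\lesssim e^{-tm}|\mathbb T|\,Q_v(r)\le e^{-tm}|\mathbb T|\,m^{2\gamma}D(v)^2 .$$
Apply Theorem 3 conditionally on $g$ and average. This gives
$$\|\Phi^{(m)}\|\lesssim\sqrt\Lambda\,\Big(1+\sqrt{|\mathbb T|}\,e^{-tm/2}m^\gamma D(v)\Big).$$
There are $O(\log|V|)$ values of $m$, and $\sum_me^{-tm/2}m^\gamma\lesssim t^{-\gamma}$. Summing over $m$ finishes the proof. ∎

**Proposition 8.** *Let $e_1,\dots,e_d$ be the standard basis of $\mathbb Z^d$.*

*(a) $D(e_i)\lesssim\sqrt\Lambda$ and $D(2e_i)\lesssim\sqrt\Lambda$.*

*(b) Let $k\ge1$ and $y_i,w_i\in\mathbb T$. Suppose that the event $B\subset\{0\sim v\}$ is an increasing function of the indicators $X_i=\mathbf 1\{y_i\sim y_i+w_i\}$, $1\le i\le k$. Then*
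$$D(v)\lesssim\frac{\Lambda}{\mathbb P^h(B)}\sum_{i=1}^kD(w_i).$$

*Proof.* (a) Let $v$ be $e_i$ or $2e_i$. Let $B$ be the event that a fixed path from $0$ to $v$, of length independent of $N$, is open. Then $\mathbb P(B)\gtrsim1$ by (A1) and (A2), and $\operatorname{Var}(\sum_x\mathbf 1_{B_x})\lesssim|\mathbb T|$ by (A3).

Lemmas 6 and 7 and Cauchy–Schwarz give $t^{2\gamma}Q_v(t)\lesssim\sqrt\Lambda\,D(v)$ for $t\in[h,1]$. Hence $D(v)^2\lesssim\sqrt\Lambda\,D(v)$.

(b) The function $\sum_iX_i-\mathbf 1_B$ is nondecreasing in each $X_i$, so it is an increasing function of the configuration. By FKG, each of its translates has nonnegative covariance with $S_v$. The translates of $X_i$ sum to $S_{w_i}$. Therefore Lemmas 6 and 7 give, for $t\in[h,1]$,
$$\mathbb P^t(B)\,|\mathbb T|\,Q_v(t)\le\sum_i\operatorname{Cov}^t(S_v,S_{w_i})\lesssim\Lambda\,|\mathbb T|\,t^{-2\gamma}D(v)\sum_iD(w_i).$$
Use $\mathbb P^t(B)\ge\mathbb P^h(B)$, multiply by $t^{2\gamma}$, take the supremum over $t$, and divide by $D(v)$. ∎

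## 4. Proof of Theorem 2

Put $\varepsilon=J^{-1/20}$, and assume that $M(h)=\mathbb P^h(0\in\mathcal G)\ge\varepsilon$. Our choice of $N$ gives $\Lambda\lesssim\log J$. We take $h$ small, and $o(1)$ refers to $h\to0$, uniformly over $\kappa$-admissible laws.

### 4.1 Growth of $D$

**Lemma 9.** *Uniformly in $r\ge1$ and in $v\in\mathbb Z^d$ with $|v|_\infty\le r$, we have $D(v)\le h^{-o(1)}r^{4/3}$.*

*Proof.* We begin with a crude bound. The event $\{0\sim v\sim v+w\}$ holds when all three points lie in $\mathcal G$, so by FKG it has $\mathbb P^h$-probability at least $\varepsilon^3$. For small $h$, Proposition 8(b) gives
$$D(v+w)\le J\max\{D(v),D(w)\}.\tag{6}$$
Since $J^d=h^{-o(1)}$, it suffices to treat multiples of one basis vector $e$.

Put
$$\lambda=2\lceil J^{4/5}\rceil,\qquad D_j=\max\{D(ae):a\in\mathbb Z,\ |a|\le2\lambda^j\}\quad(j\ge0).$$
Applying (6) $\lceil\log_2\lambda\rceil$ times shows that, for every $j$,
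$$D_{j+1}\le\exp(O(\log^2J))\,D_j.\tag{7}$$
We now show that a much better bound holds for most $j$.

**Good scales.** For an interval $I$ of integers, let $f(I)$ be the fraction of $a\in I$ with $ae\in\mathcal G$. Put $\alpha(r)=\mathbb E^h[f(\{1,\dots,r\})^2]\in[0,1]$. If $I$ is split into $l$ intervals $I_1,\dots,I_l$ of length $r$, stationarity gives
$$\sum_{i=1}^l\mathbb E^h\big[(f(I_i)-f(I))^2\big]=l\,\big(\alpha(r)-\alpha(lr)\big).\tag{8}$$
In particular $\alpha(lr)\le\alpha(r)$.

Call $j$ *good* if $\alpha(\lambda^j)-\alpha(2\lambda^{j+1})\le\varepsilon^3/(128\lambda)$. Since $\lambda$ is even,
$$\sum_{j\ge0}\big(\alpha(\lambda^j)-\alpha(2\lambda^{j+1})\big)\le\sum_{j\ge0}\big(\alpha(\lambda^j)-\alpha(\lambda^{j+2})\big)\le2 .$$
So at most $256\lambda\varepsilon^{-3}=O(J^{19/20})$ values of $j$ are not good.

**A chain at a good scale.** Let $j$ be good. Split $I=\{1,\dots,2\lambda^{j+1}\}$ into consecutive intervals $I_1,\dots,I_{2\lambda}$ of length $\lambda^j$.

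The variable $f(I)$ is at most $1$ and has mean at least $\varepsilon$. Hence $f(I)\ge\varepsilon/2$ with probability at least $\varepsilon/2$. By (8) and Markov's inequality, the probability that $|f(I_i)-f(I)|\ge\varepsilon/4$ for some $i$ is at most $\varepsilon/4$. Thus
$$\mathbb P^h\big(f(I_i)\ge\varepsilon/4\text{ for every }i\big)\ge\varepsilon/4 .$$

Sample $k=\lceil4\varepsilon^{-1}\log(4\lambda)\rceil$ independent uniform points from each $I_i$. On the event just displayed, the probability that one of the $2\lambda$ samples contains no $a$ with $ae\in\mathcal G$ is at most $2\lambda\exp(-k\varepsilon/4)\le1/2$. So there are deterministic sets $\Sigma_i\subset I_i$, with $|\Sigma_i|\le k$, such that
$$\mathbb P^h\big(\text{every }\Sigma_i\text{ contains some }a\text{ with }ae\in\mathcal G\big)\ge\varepsilon/8.\tag{9}$$

Let $a\in I$, say $a\in I_l$. Let $B$ be the event that there are $a_1\in\Sigma_1,\dots,a_l\in\Sigma_l$ with
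$$0\sim a_1e\sim a_2e\sim\dots\sim a_le\sim ae .$$
Then $B\subset\{0\sim ae\}$. It is an increasing function of at most $(2\lambda+1)k^2$ indicators $\mathbf 1\{y\sim y+be\}$, each with $|b|\le2\lambda^j$.

The event $B$ holds if the event in (9) holds and $0,ae\in\mathcal G$. So $\mathbb P^h(B)\ge\varepsilon^3/8$ by FKG. Proposition 8(b) gives
$$D_{j+1}\lesssim\Lambda\,\varepsilon^{-3}\lambda k^2D_j=J^{21/20+o(1)}D_j .$$
Since $\lambda^{4/3}\ge J^{16/15}$ and $16/15>21/20$, for small $h$ we obtain
$$D_{j+1}\le\lambda^{4/3}D_j\qquad\text{for every good }j.\tag{10}$$

**Conclusion.** By Proposition 8(a), $D_0\lesssim\sqrt\Lambda$. Use (10) at good scales and (7) at the others. For all $j$ this gives
$$D_j\le\exp\big(O(J^{19/20}\log^2J)\big)\,\lambda^{4j/3}=h^{-o(1)}\lambda^{4j/3}.$$
Take the least $j\geq0$ with $\lambda^j\ge r$, and note that $\lambda=h^{-o(1)}$. ∎

### 4.2 Clusters with about $1/h$ sites are rare

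Let $r=\lceil h^{-7/20}\rceil$, which is less than $N$, and let $\Gamma=\{1,\dots,r\}^d\subset\mathbb T$. For a set $C$ put
$$\pi_C=\frac{|C\cap\Gamma|}{r^d},\qquad\beta_C=e^{-h|C|}\big(1-e^{-h|C|}\big).$$
By stationarity, $M(2h)-M(h)=\mathbb E\sum_C\pi_C\beta_C$. Hence
$$\big(M(2h)-M(h)\big)^2\le\mathbb E\sum_C\pi_C^2\beta_C^2+\frac1{r^{2d}}\sum_{x,y\in\Gamma}\mathbb E\big[\beta_{C_x}\beta_{C_y}\mathbf 1_{C_x\ne C_y}\big].\tag{11}$$

For the first term, $\sum_C\pi_C\beta_C\le1$ and
$$\pi_C\beta_C\le\frac{|C|e^{-h|C|}}{r^d}\le\frac1{hr^d}\le h^{1/20}.$$
So that term is at most $h^{1/20}$. This is the only step in the proof of Theorem 2 that uses $d\ge3$.

For the second term, fix $x,y\in\Gamma$ and put $v=y-x$. By stationarity and the bound $\beta_{C'}\le1-e^{-h|C'|}$,
$$\mathbb E\big[\beta_{C_x}\beta_{C_y}\mathbf 1_{C_x\ne C_y}\big]\le\frac1{|\mathbb T|}\mathbb E\sum_{C}\sum_{C'\ne C}\beta_C\beta_{C'}\,n_v(C,C')\le\frac1{|\mathbb T|}\mathbb E^h\sum_{C\text{ unmarked}}\big(1-e^{-h|C|}\big)\,n_v(C,\mathcal G).$$
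We have $\sum_C(1-e^{-h|C|})^2\le h|V|$. By Cauchy–Schwarz and Lemma 9, the last expression is at most
$$\Big(\frac{h|V|}{|\mathbb T|}\,Q_v(h)\Big)^{1/2}\lesssim h^{1/2-\gamma}D(v)\le h^{\frac12-\frac1{100}-\frac7{15}-o(1)}=h^{\frac7{300}-o(1)}.$$
Both $1/20$ and $7/300$ exceed $1/50$. So the right side of (11) is at most $h^{1/50}$ for small $h$, and Theorem 2 follows. ∎

## 5. Proof of Theorem 1

### 5.1 Preliminary reductions

Bond percolation is site percolation on the periodic graph obtained by subdividing every edge, with the original vertices always open. Subdivision does not decrease cluster sizes, and it preserves finiteness. So it suffices to treat site models.

In (B) there is no infinite cluster for small $p>0$, by counting paths.

In (G), put $\rho_-=\min\rho>0$ and $\rho_+=\max\rho<\infty$. The sum of $f$ over $k$ distinct sites has variance at most $k\rho_+$. So for $\ell<0$ these sites are all open with probability at most $\exp(-k\ell^2/(2\rho_+))$. Counting paths gives $\ell_c>-\infty$. The same bound for closed sites, with Peierls' argument, gives $\ell_c<\infty$.

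Fix a subcritical value $p_0>0$ or $\ell_0\in\mathbb R$. By monotonicity, the bound of Theorem 1 at this value implies the bound at all smaller values. We therefore assume $p\ge p_0$ or $\ell\ge\ell_0$. All constants below are uniform over this range.

### 5.2 Admissible models on the torus

Let $M_\infty(h)=\mathbb E[1-e^{-h|C_o|}]$ in the infinite model. We construct a $\kappa$-admissible model on $G_N$, with $N$ as in Theorem 2 and $\kappa$ independent of $h$, such that for small $h$
$$|M(t)-M_\infty(t)|\le h\qquad\text{for }t\in\{h,2h\}.\tag{12}$$
The configuration in the ball of radius $R=\lceil h^{-2}\rceil$ around $o$ determines $\min\{|C_o|,R\}$. It therefore determines $e^{-t|C_o|}$ up to an error $e^{-1/h}$. So for (12) it suffices that the two laws on this ball be within $h/2$ in total variation.

**Case (B).** Take the product measure on $G_N$. Properties (A1)–(A3) hold with $g$ constant, and the laws on the ball coincide.

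**Case (G).** Take the centred Gaussian field on $\mathbb T$ with covariance $K_N(x)=\sum_{y\in\mathbb Z^d}K(x+Ny)$. The eigenvalues of its covariance matrix are values of $\rho$, so they lie in $[\rho_-,\rho_+]$. Property (A1) follows. Property (A2) follows from Pitt's theorem [Pi] that a Gaussian vector with nonnegative covariances satisfies FKG.

For (A3), write the field as $g+\sqrt{\rho_-}\,\xi$. Here $\xi$ is a standard Gaussian vector, and $g$ is an independent Gaussian vector with covariance at most $(\rho_+-\rho_-)I$. The sites are independent given $g$.

For a function $F$ of $\omega$, put $U(g)=\mathbb E[F\mid g]$. Then $\partial_xU=\rho_-^{-1/2}\,\mathbb E[F\xi_x\mid g]$, so Bessel's inequality gives $|\nabla U|^2\le\operatorname{Var}(F\mid g)/\rho_-$. The Gaussian Poincaré inequality gives $\operatorname{Var}U\le(\rho_+-\rho_-)\,\mathbb E|\nabla U|^2$. Therefore
$$\operatorname{Var}F=\operatorname{Var}U+\mathbb E\operatorname{Var}(F\mid g)\le\frac{\rho_+}{\rho_-}\,\mathbb E\operatorname{Var}(F\mid g).$$

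Finally, $|K_N(x)-K(x)|=O(N^{-\beta})$ for $|x|_\infty\le N/2$. On the ball, both covariance matrices are at least $\rho_-I$, and they differ by $O(R^dN^{-\beta})$ in Hilbert–Schmidt norm. By the formula for Gaussian relative entropy and Pinsker's inequality, the total variation distance is $O(R^dN^{-\beta})=o(h)$. This proves (12).

### 5.3 The tail bound

Write $\varepsilon(h)=(\log1/h)^{-1/20}$. By Theorem 2 and (12), for all small $h$,
$$M_\infty(h)\ge2\varepsilon(h)\quad\Longrightarrow\quad M_\infty(2h)-M_\infty(h)\le3h^{1/100}.\tag{13}$$
Fix a small $h$ and put $h_k=2^{-k}h$. Then $M_\infty(h_k)\to\theta$ as $k\to\infty$.

If $M_\infty(h_k)\ge2\varepsilon(h_k)$ for every $k\ge1$, summing (13) gives $M_\infty(h)-\theta=O(h^{1/100})$.

Otherwise, let $k\ge1$ be the first index at which this fails. By concavity,
$$M_\infty(h_{k-1})\le2M_\infty(h_k)\le4\varepsilon(h).$$
Summing (13) over the earlier indices gives $M_\infty(h)\le4\varepsilon(h)+O(h^{1/100})$.

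In both cases $M_\infty(h)-\theta=O(\varepsilon(h))$. Since
$$(1-e^{-1})\,\mathbb P(n\le|C_o|<\infty)\le M_\infty(1/n)-\theta,$$
the main bound of Theorem 1 follows, after enlarging $A$ to cover small $n$.

### 5.4 The consequences

The event $\{|C_o|\ge n\}$ depends on $O(n^d)$ sites. In the standard monotone coupling, changing the parameter by $\delta$ changes each site with probability $O(\delta)$. So $\mathbb P(|C_o|\ge n)$ is an $O(n^d)$-Lipschitz function of the parameter.

By the main bound these functions converge uniformly to $\theta$. Hence $\theta$ is continuous. It vanishes below the critical value, so it vanishes at that value too. This is statement 1.

Statement 2 follows because a cluster reaching distance $R$ has at least $R$ sites, and is finite at criticality.

For statement 3, at distance $\delta$ above criticality we have
$$\theta\le\mathbb P(|C_o|\ge n)\le A(\log n)^{-1/20}+O(n^d\delta).$$
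Take $n=\lceil\delta^{-1/(2d)}\rceil$. ∎

## References

[AKN] M. Aizenman, H. Kesten, C. M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. *Comm. Math. Phys.* 111 (1987).

[BR] A. Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502.

[Ce] R. Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. *Ann. Probab.* 43 (2015).

[DM] V. Dewan, S. Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. arXiv:2102.12123.

[EG] R. Eldan, R. Gross. Concentration on the Boolean hypercube via pathwise stochastic analysis. *Invent. Math.* 230 (2022).

[FH] R. Fitzner, R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. *Electron. J. Probab.* 22 (2017).

[Ha] T. E. Harris. A lower bound for the critical probability in a certain percolation process. *Proc. Camb. Phil. Soc.* 56 (1960).

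[HS] T. Hara, G. Slade. Mean-field critical behaviour for percolation in high dimensions. *Comm. Math. Phys.* 128 (1990).

[H1] T. Hutchcroft. Locality of the critical probability for transitive graphs of exponential growth. *Ann. Probab.* 48 (2020).

[H2] T. Hutchcroft. Power-law bounds for critical long-range percolation below the upper-critical dimension. *Probab. Theory Related Fields* 181 (2021).

[Is] *Polynomial one-arm decay for the critical Ising model in dimension three.* arXiv:2612.12311.

[JLS] Jiang, Lang, Sun. A connection inequality for the random-cluster model. arXiv:2610.26419.

[Jo] J. Jorritsma. Exploration-based proof of the Kozma–Nitzan inequality. arXiv:2612.12949.

[KN] G. Kozma, S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

[Le] J. Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on $\mathbb Z^d$ in all dimensions $d\ge2$, in Lean 4/Mathlib. 2026.

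[O1] OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, 2026.

[O2] OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, 2026.

[Pe] Y. R. Pei. No infinite cluster at criticality for long-range percolation with fast-decaying interactions. arXiv:2611.01490.

[Pi] L. D. Pitt. Positively correlated normal variables are associated. *Ann. Probab.* 10 (1982).

[Ta] M. Talagrand. How much are increasing sets positively correlated? *Combinatorica* 16 (1996).
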